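\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ms}{\mathscr}
\newcommand{\hhh}{\mathscr H}
\newcommand{\fff}{\mathscr F}
\newcommand{\hf}{H_{\rm f}}
\newcommand{\vp}{\hat\varphi}
\newcommand{\add}{a^\dagger}
\newcommand{\Sy}{\mathcal S}
\newcommand{\WW}{\mathcal W}
\newcommand{\tH}{\tilde H}
\newcommand{\ve}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\supp}{\operatorname{supp}}

\title{\sc Absolutely continuous spectrum of the semi-relativistic Pauli-Fierz model}
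\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine the spectral type of the semi-relativistic Pauli-Fierz Hamiltonian
$$H=\sqrt{(p-A)^2+M^2}+V+\hf,\qquad M>0,$$
with massless photons, at every nonzero coupling and without infrared cutoff. The potential need not be smooth or decay. Apart from conditions needed to define $H$, we ask only that $E=\inf\sigma(H)$ lie below the ionization threshold. If the ultraviolet cutoff function is continuous and has no zeros, or if $V$ is confining, then $H$ is purely absolutely continuous on the orthogonal complement of its ground states. Thus there is no excited eigenvalue and no singular continuous spectrum, whether below, at or above the ionization threshold. The subcritical Coulomb potential is covered. The proof is based on causality and uses neither a Mourre estimate nor the Fermi golden rule.
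\end{abstract}

\section{Introduction}
An excited atom is expected to radiate. In spectral terms, coupling to the radiation field should remove all singular spectrum except the ground state. In this paper we prove this for the semi-relativistic Pauli-Fierz (SRPF) model.

The model describes a spinless particle of mass $M$ in a potential $V$, minimally coupled to a quantized vector potential $A$ with ultraviolet cutoff $\vp$. Its Hamiltonian acts in $\hhh=L^2(\RR^3)\otimes\fff$ and is given by
\begin{equation}
H=\sqrt{(p-A)^2+M^2}+V+\hf .
\end{equation}
Let $E=\inf\sigma(H)$, and let $\Sigma$ be the ionization threshold. For photons of mass $m>0$ and confining $V$, Hidaka and Hiroshima \cite{HH} showed that $\sigma_{\rm ess}(H)=[E+m,\infty)$. For physical photons, $m=0$, the whole spectrum is essential, and two questions arise:
\begin{description}
\item[1.] Can $H$ have an eigenvalue larger than $E$?
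\item[2.] Can $H$ have singular continuous spectrum?
\end{description}
We show that both answers are negative if $M>0$, $E<\Sigma$ and $\vp$ is continuous without zeros:
\begin{equation}\label{intro}
\hhh=\ker(H-E)\oplus\hhh_{\rm ac}(H).
\end{equation}
This holds for every value of the charge, and whatever the spectral type of the uncoupled operator $\sqrt{p^2+M^2}+V$ may be. For a sharp cutoff at $|k|=\Lambda$ we exclude singular spectrum in $(E,\Sigma+\Lambda)$, which again gives \eqref{intro} when $V$ is confining. We do not treat spin, several particles, or the case $M=0$. The last one is allowed in \cite{HH}, but our light cone estimate needs $M>0$.

Earlier work on the SRPF model has mainly concerned the lower part of the spectrum: binding \cite{HS,KMS}, exponential localization \cite{MS}, and ground states \cite{HH,HHS,KMS}. Asymptotic fields were constructed in \cite{FGS}. We know of no result on questions 1 and 2 for this model. For the non-relativistic Pauli-Fierz model they were studied in \cite{BFS,BFSS,FP,FGSi}, at small coupling and below the ionization threshold. There the excited states are removed by perturbative decay conditions such as the Fermi golden rule. For confined systems coupled linearly to the field, \cite{GGM} excludes singular continuous spectrum at all couplings, but not excited eigenvalues.

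The proof has four steps.
\begin{description}
\item[(a)] A vector $\psi$ in the singular subspace contains no incoming and no outgoing photons.
\item[(b)] Let $\chi$ have lower energy, below $\Sigma$. By (a), certain matrix elements between $\psi$ and $\chi$ do not respond to low-frequency classical waves. The response is causal, so it vanishes at all frequencies.
\item[(c)] To second order, a wave of very high frequency acts as a change of $M^2$ along light rays. Hence the response to local changes of the mass vanishes as well.
\item[(d)] Changes of the mass with large wave number measure the position of the particle. By iteration, $\psi$ is orthogonal to a nonzero subspace invariant under $x$ and $H$. This forces $\psi=0$.
\end{description}
The passage from causality to analyticity in (b) is the principle behind dispersion relations \cite{GGT}. Recovering a light ray transform from high-frequency waves, as in (c), is a method of inverse scattering theory \cite{St}. Our asymptotic fields are built by Cook's method and a propagation estimate, following \cite{FGS,GZ}. Exponential light cone bounds without the quantized field were proved by analytic deformation in \cite{SW,BFG}.

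Section 2 defines $H$ and states the results. Section 3 contains localization estimates, and Section 4 treats asymptotic fields. Steps (b) and (c) are carried out in Section 5, and step (d) in Section 6. Two auxiliary facts are proved in the Appendix.

\section{Definitions and the main theorems}
Let $\fff$ be the boson Fock space over $\ms K=L^2(\RR^3\times\{1,2\})$, with vacuum $\Omega$. Scalar products are linear in the second argument, and $a(f)=\add(f)^*$. We put $\omega(k)=|k|$, $\hf=d\Gamma(\omega)$ and $\jp{x}=(1+|x|^2)^{1/2}$. With polarization vectors $e^1(k),e^2(k)$, the radiation field is
$$A_\mu(x)=\add(\phi_{x,\mu})+a(\phi_{x,\mu}),\qquad
\phi_{x,\mu}(k,r)=\frac{\vp(k)}{\sqrt{2|k|}}\,e^r_\mu(k)e^{-ik\cdot x}.$$
The charge is included in $\vp$. Let $\Gamma$ be the open set of all $r>0$ such that $1/\vp$ is essentially bounded in a neighbourhood of the sphere $|k|=r$.

\begin{assumption}\label{A1}
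$\vp(k)=\overline{\vp(-k)}$, the functions $\vp/\omega$ and $\omega^{3/2}\vp$ are square integrable, and $0$ belongs to the closure of $\Gamma$.
\end{assumption}

For a Gaussian cutoff $\Gamma=(0,\infty)$, and for a sharp cutoff $\Gamma=(0,\Lambda)$. For a nonzero radial charge distribution $\varphi\in C_{\rm c}^\infty(\RR^3)$, the set $\Gamma$ is dense in $(0,\infty)$.

Let $\hhh_{\rm fin}$ be the algebraic tensor product of $C_{\rm c}^\infty(\RR^3)$ and the finite particle vectors built from $C_{\rm c}^\infty$ functions. Put $p_A=p-A(x)$. The operator $p_A^2$ is essentially self-adjoint on $\hhh_{\rm fin}$ \cite[Section 2.1]{HHS}. We fix $M>0$ and set
$$h=\sqrt{p_A^2+M^2}.$$
The components of $p_A$ extend to $D(h)$, and $\|h\Psi\|^2=\|p_A\Psi\|^2+M^2\|\Psi\|^2$. Since $A$ is $\hf^{1/2}$-bounded, $D(h)\cap D(\hf^{1/2})=D(|p|)\cap D(\hf^{1/2})$.

\begin{assumption}\label{A2}
$V=V_+-V_-$ with $V_\pm\ge0$. The function $V_+$ is locally bounded, and $V_-\le\kappa|p|+C$ as forms for some $\kappa<1$.
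\end{assumption}

The diamagnetic inequality \cite{Hi} gives $V_-\le\kappa h+C$.

\begin{df}
The SRPF Hamiltonian $H$ is the form sum $h+V+\hf$, with form domain $Q(H)=D(h^{1/2})\cap D(V_+^{1/2})\cap D(\hf^{1/2})$. We set $E=\inf\sigma(H)$ and
$$\Sigma=\lim_{R\to\infty}\inf\{(\Psi,H\Psi)\mid \Psi\in Q(H),\ \|\Psi\|=1,\ \Psi(x)=0\text{ for }|x|<R\}.$$
\end{df}

Whenever the operator sum is self-adjoint, as in \cite{HH,HHS}, it equals $H$. We write $\tH=H-E+1$, so that $h+\hf\le C\tH$. Our main result is the following.

\begin{thm}\label{main}
Let $M>0$. Suppose Assumptions \ref{A1} and \ref{A2}, and $E<\Sigma$. Then $\sigma(H)=[E,\infty)$, and $H$ is purely absolutely continuous on the open set $(E,\Sigma)+\Gamma$. In particular:
\begin{enumerate}
\item[\rm(1)] If $\Gamma$ is dense in $(0,\infty)$, or if $\Sigma=\infty$, then \eqref{intro} holds.
\item[\rm(2)] If $\Gamma\supset(0,\Lambda)$, then $H$ has no singular spectrum in $(E,\Sigma+\Lambda)$.
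\end{enumerate}
\end{thm}

\begin{cor}\label{cor}
Let $M>0$ and suppose Assumptions \ref{A1} and \ref{A2}. Then \eqref{intro} holds in each of the following cases.
\begin{enumerate}
\item[\rm(1)] $V(x)\to\infty$ as $|x|\to\infty$.
\item[\rm(2)] $\Gamma$ is dense in $(0,\infty)$, and some real normalized $f\in C_{\rm c}^\infty(\RR^3)$ satisfies
\begin{equation}\label{bind}
(f,(\sqrt{p^2+M^2}-M+V)f)<\liminf_{|x|\to\infty}V(x).
\end{equation}
\end{enumerate}
\end{cor}
\begin{proof}
In case (1) we have $\Sigma=\infty$. In case (2) we have $E<\Sigma$ by Lemma \ref{binding}.
\end{proof}

The potential $V=-\gamma/|x|$, $0<\gamma<2/\pi$, satisfies Assumption \ref{A2} by Kato's inequality and \eqref{bind} by scaling. Condition \eqref{bind} also holds for any bounded potential to which a deep enough well is added. The existence of a ground state is a separate question \cite{HHS,KMS} and is not used below.

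From now on the hypotheses of Theorem \ref{main} are in force.

\section{Localization}
\subsection{Perturbations of the square root}
We define
$$\Sy(B)=\int_0^\infty e^{-\tau h}Be^{-\tau h}d\tau .$$
For bounded $B$ we have $\|\Sy(B)\|\le\|B\|/2M$. Let $b:\RR^3\to\CC^3$ be a vector field with $\tn{b}=\|b\|_\infty+\|\dv b\|_\infty<\infty$. We put
$$X_b=p_A\cdot b+b\cdot p_A,\qquad J[b]=-\Sy(X_b).$$
The dot product is always bilinear.

\begin{lem}\label{root}
{\rm(1)} $\|J[b]\|\le C\tn b$. This remains true if $b$ has values in $\CC^3\otimes\ms Z$ for a Hilbert space $\ms Z$, and $J[b]$ is regarded as a map from $\hhh$ to $\hhh\otimes\ms Z$.

{\rm(2)} Let $G$ be a function on $\RR^3$. If $\tn b+\|G\|_\infty$ is small, the equation
\begin{equation}\label{ric}
K=J[b]+\Sy(b\cdot b+G-K^2)
\end{equation}
has a unique small solution $K=K(b,G)$, which is analytic in $(b,G)$. For $\Phi,\Psi\in D(h)$,
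\begin{equation}\label{square}
((h+K^*)\Phi,(h+K)\Psi)=(h\Phi,h\Psi)+(\Phi,(b\cdot b+G-X_b)\Psi).
\end{equation}
For real $b$ and $G$ we have $h+K=\sqrt{(p_A-b)^2+M^2+G}$. We write $K(b)=K(b,0)$.

{\rm(3)} If $\dv b_\nu=0$ and $b_\nu\to0$ weak-$*$ in $L^\infty$, then $J[b_\nu]\to0$ strongly.
\end{lem}
\begin{proof}
(1) We have $X_b=2b\cdot p_A-i\dv b=2p_A\cdot b+i\dv b$. So $X_bh^{-1}$ and $h^{-1}X_b$ have norm at most $C\tn b$. By interpolation so does $h^{-1/2}X_bh^{-1/2}$. Now use the Schwarz inequality and $\int_0^\infty\|h^{1/2}e^{-\tau h}\Psi\|^2d\tau=\frac12\|\Psi\|^2$. The same argument applies to $\ms Z$-valued fields.

(2) The contraction principle solves \eqref{ric}. As forms on $D(h)$ we have $h\Sy(B)+\Sy(B)h=B$, both for bounded $B$ and for $B=X_b$. This gives \eqref{square}. For real data $K$ is self-adjoint by uniqueness, and $h+K>0$. So $h+K$ is the square root of the form in \eqref{square}.

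(3) Let $u_\nu\to0$ weak-$*$ in $L^\infty$, and let $g\otimes\Xi\in\hhh_{\rm fin}$. Then $u_\nu g\to0$ in $H^{-1}(\RR^3)$. For $\Psi\in D(h)$ the function $x\mapsto(\Xi,\Psi(x))_\fff$ has $H^1$-norm at most $C_\Xi\|h\Psi\|$. By duality $h^{-1}(u_\nu g\otimes\Xi)\to0$. Hence $e^{-\tau h}u_\nu\to0$ strongly for $\tau>0$. For $\Psi\in D(h)$, apply dominated convergence to $J[b_\nu]\Psi=-2\int e^{-\tau h}b_\nu\cdot p_Ae^{-\tau h}\Psi\,d\tau$. By (1) the convergence extends to all $\Psi$.
\end{proof}

Fix a small $\eta_0>0$. A {\it weight} is a function $w=e^F$ with $F\in C^2(\RR^3;\RR)$ and $\tn{\nabla F}\le\eta_0$. For small real $z$,
\begin{equation}\label{gauge}
e^{izF}he^{-izF}=h+K(z\nabla F),\qquad e^{izF}He^{-izF}=H+K(z\nabla F).
\end{equation}
In particular $i[h,F]=-J[\nabla F]$. Analytic continuation to $z=-i$ gives
\begin{equation}\label{conj}
we^{-\tau h}w^{-1}=e^{-\tau(h+K_w)},\qquad we^{-itH}w^{-1}=e^{-it(H+K_w)},
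\end{equation}
where $K_w=K(-i\nabla F)$ and $\|K_w\|\le C\tn{\nabla F}\le M/4$. The operator $h+K_w-M/2$ is sectorial. Together with Duhamel's formula this shows that $\Delta_\tau=e^{-\tau(h+K_w)}-e^{-\tau h}$ satisfies
\begin{equation}\label{delta}
\|\Delta_\tau\|\le C\tn{\nabla F}\tau e^{-M\tau/2},\qquad
\|he^{-\tau(h+K_w)}\|\le C(1+\tau^{-1})e^{-M\tau/2}.
\end{equation}

We call an operator $B$ {\it local} if $\|wBw^{-1}\|$ is bounded uniformly over all weights. Bounded functions of $x$, $e^{-\tau h}$ and $e^{-itH}$ are local, and $\Sy$ preserves locality. Moreover $\|wJ[b]w^{-1}\|\le C\tn b$. Indeed, $e^{izF}J[b]e^{-izF}$ is the derivative of $K$ at $z\nabla F$ in the direction $b$, and this is analytic in $z$.

\begin{lem}\label{weight}
If $\dv b=0$ and $w$ is a weight, then $\|J[b]\Psi\|\le C\|b/w\|_\infty\|w\Psi\|$. This also holds for $\ms Z$-valued $b$.
\end{lem}
\begin{proof}
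Put $\tilde b=b/w$. Then $\dv\tilde b=-\tilde b\cdot\nabla F$, and
$$J[b]w^{-1}=-2\int_0^\infty e^{-\tau h}\,p_A\cdot\tilde b\,(e^{-\tau h}+\Delta_\tau)d\tau .$$
The first part equals $J[\tilde b]+i\Sy(\dv\tilde b)$. The second is bounded by $C\|\tilde b\|_\infty$, because of \eqref{delta} and $\|he^{-\tau h}\|\le C/\tau$.
\end{proof}

\subsection{Propagation estimates}
For $0<\eta\le\eta_0$ we set
$$\|\Psi\|_\eta=\sup_{|n|=1}\|e^{\eta n\cdot x}\Psi\|.$$
Local operators are bounded in this norm. In the next lemma it is essential that the speed is exactly $1$.

\begin{lem}\label{cone}
$\|e^{-itH}\Psi\|_\eta\le e^{\eta|t|}\|\Psi\|_\eta$.
\end{lem}
\begin{proof}
Write $h+K(-i\eta n)=R+iB$ with $R>0$ self-adjoint on $D(h)$ and $B$ bounded and self-adjoint. By \eqref{conj} it is enough to show $\|B\|\le\eta$. The real and imaginary parts of \eqref{square} read
$$\|R\Psi\|^2=\|B\Psi\|^2+\|p_A\Psi\|^2+(M^2-\eta^2)\|\Psi\|^2,\qquad RB+BR=2\eta\,n\cdot p_A.$$
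The first identity gives $\|n\cdot p_A\Psi\|\le\|R\Psi\|$. Hence $\pm n\cdot p_A\le R$ by the Heinz inequality. The second gives $B=2\eta\int_0^\infty e^{-\tau R}\,n\cdot p_A\,e^{-\tau R}d\tau$. Therefore $\pm B\le\eta$.
\end{proof}

Results of the following type are well known \cite{BFS,Gr,MS}. We include a proof for our class of potentials.

\begin{lem}\label{decay}
For $\mu<\Sigma$ there is $\eta>0$ such that $\|\chi\|_\eta\le C\|\chi\|$ for all $\chi\in\Ran1_{(-\infty,\mu]}(H)$.
\end{lem}
\begin{proof}
Take a smooth partition $j_0^2+j_1^2=1$ on the scale $R$, with $j_0$ compactly supported and $j_1=0$ for $|x|<R$. Since $\|[h,j_i]\|\le C/R$, we have $H=j_0Hj_0+j_1Hj_1+O(1/R)$. So for large $R$ and $c$ there is $\delta>0$ with $H'=H+cj_0^2\ge\mu+2\delta$. Then
$$\chi=\int_0^\infty e^{-\tau H'}cj_0^2e^{\tau H}\chi\,d\tau.$$
As in \eqref{conj}, $\|e^{\eta n\cdot x}e^{-\tau H'}e^{-\eta n\cdot x}\|\le e^{-\tau(\mu+\delta)}$ for small $\eta$. The lemma follows.
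\end{proof}

The next estimate says that the particle does not stay near the light cone.

\begin{lem}\label{smooth}
$\displaystyle\int_\RR\|\jp{|x|-|t|}^{-1}e^{-itH}\Psi\|^2dt\le C\|\tH^3\Psi\|^2$.
\end{lem}
\begin{proof}
We treat $t\ge0$; negative times are symmetric. For small $\ve>0$ put
$$r=(|x|^2+\ve^{-2})^{1/2},\quad u=\nabla r,\quad \Theta=\arctan\ve(t-r),\quad w=\jp{\ve(t-r)}^{-1}.$$
Then $|u|\le1$ and $|\dv u|\le3\ve$. The function $w$ is a weight with $\tn{\nabla\log w}\le C\ve$, and $3w\ge\jp{|x|-t}^{-1}$. We have
$$\partial_t\Theta+i[H,\Theta]=\ve(w^2+J[w^2u]).$$
Since $X_{w^2u}=wX_uw$ and $we^{-\tau h}=(e^{-\tau h}+\Delta_\tau)w$, the bounds \eqref{delta} give $J[w^2u]=w(J[u]+O(\ve))w$.

Next, $\|X_u\Psi\|\le2\|p_A\Psi\|+3\ve\|\Psi\|$. For small $\ve$ this implies $\|\frac12X_u\Psi\|\le(1+\ve)\|(h^2-M^2/2)^{1/2}\Psi\|$. By the Heinz inequality, $\pm\frac12X_u\le(1+\ve)h-M^2/(4h)$. Hence
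$$1+J[u]=\Sy(2h-X_u)\ge\tfrac14M^2h^{-2}-\ve.$$
With $\Psi_t=e^{-itH}\Psi$ and $\|\Psi\|=1$ we obtain, for every $L>0$,
\begin{equation}\label{prop}
\ve\int_0^L\big(w\Psi_t,(\tfrac14M^2h^{-2}-C\ve)w\Psi_t\big)dt\le\pi .
\end{equation}

Let $\lambda\ge1$. Let $Z\le L$ be the supremum of $\int_0^L\|w\Psi_t\|^2dt$ over unit vectors $\Psi\in\Ran1_{[1,\lambda]}(\tH)$. Since $[H,w]=-K_ww$, such vectors satisfy
$$\int_0^L(w\Psi_t,hw\Psi_t)dt\le C\int_0^L\|w\Psi_t\|(\|w\tH\Psi_t\|+\|w\Psi_t\|)dt\le C_1\lambda Z.$$
Insert $h^{-2}\ge3d^{-2}-2d^{-3}h$ with $d=2C_1\lambda$ into \eqref{prop}, and take the supremum over $\Psi$. This gives $\ve(\frac12M^2d^{-2}-C\ve)Z\le\pi$. Choosing $\ve$ to be a small multiple of $\lambda^{-2}$, we get $Z\le C\lambda^4$ uniformly in $L$. A dyadic decomposition in $\tH$ completes the proof.
\end{proof}

\section{Asymptotic fields}
We write $\alpha_t(B)=e^{itH}Be^{-itH}$. Let $\ms U$ be the Banach space of complex divergence-free fields $b(x,t)$, continuous in $t$ with values in $L^\infty$, such that
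$$\|b\|_*=\sup_{x,t}\jp t\jp{|x|-|t|}|b(x,t)|<\infty.$$
Put $J_b(t)=\alpha_t(J[b(t)])$. The function $\jp{|x|-|t|}^{-1}$ is comparable to a weight, uniformly in $t$. So Lemmas \ref{weight} and \ref{smooth} give
\begin{equation}\label{L1}
\|J_b(t)\Psi\|\le C\|b\|_*N_\Psi(t),\qquad \int_{|t|\ge L}N_\Psi(t)dt\le C\jp L^{-1/2}\|\tH^3\Psi\|,
\end{equation}
where $N_\Psi(t)=\jp t^{-1}\|\jp{|x|-|t|}^{-1}e^{-itH}\Psi\|$. The same holds for $\ms Z$-valued $b$.

Let $\ms U_0$ be the space of divergence-free solutions of the wave equation with $C_{\rm c}^\infty$ Cauchy data. By Kirchhoff's formula, each $b\in\ms U_0$ is $O(\jp t^{-1})$ and vanishes unless $|x|-|t|$ lies in a bounded set. Thus $\ms U_0\subset\ms U$. For $b\in\ms U_0$ the delayed wave
$$b^T(x,t)=b(x,t-T)$$
depends continuously on $T$ in $\ms U$, and $\|b^T\|_*\le C\jp T^2\|b\|_*$.

Let $\ms K_{\rm c}$ consist of the bounded $f\in\ms K$ with compact support in $k\ne0$. For $f\in\ms K_{\rm c}$ put $f_t=e^{-it\omega}f$ and $b_f(x,t)=(\phi_x,f_t)$. This is a divergence-free wave of positive frequency. Let $\mathfrak f$ be the set of $f\in\ms K_{\rm c}$ supported in $|k|\in\Gamma$ for which $b_f\in\ms U$.

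\begin{lem}\label{filter}
Let $b\in\ms U_0$, and let $\hat\theta(\nu)=\int\theta(T)e^{i\nu T}dT$ belong to $C_{\rm c}^\infty(\Gamma)$. Then $\int\theta(T)b^TdT=b_f$ for some $f\in\mathfrak f$ supported in $|k|\in\supp\hat\theta$.
\end{lem}
\begin{proof}
Write $b=\sum_\pm\int\beta_\pm(k)e^{i(k\cdot x\mp|k|t)}dk$, with $\beta_\pm$ transversal and locally bounded on $k\neq0$. The integral over $T$ converges in $\ms U$. It removes $\beta_-$ and multiplies $\beta_+$ by $\hat\theta(|k|)$. Take $f(k,r)=\sqrt{2|k|}\,\hat\theta(|k|)\,e^r(k)\cdot\beta_+(k)/\overline{\vp(k)}$.
\end{proof}

Let $u=(b,G)$ be a small time-dependent pair with $\dv b=0$. We define $U_u(t,s)$ by the Dyson series for
$$i\partial_tU_u(t,s)=\alpha_t(K(u(t)))U_u(t,s),\qquad U_u(s,s)=1.$$
If $G=0$ we write $U_b$. Further, let
$$\WW(f)=e^{\add(f)-a(f)},\qquad \WW_t=\alpha_t(\WW(f_t)),\qquad a_t^\#(f)=\alpha_t(a^\#(f_t)).$$

\begin{lem}\label{cov}
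For small $f\in\ms K_{\rm c}$, $b=b_f+\overline{b_f}$ and small real $c$,
\begin{equation}\label{covar}
U_{c+b}(t,s)=\WW_t^*U_c(t,s)\WW_s .
\end{equation}
For all $f\in\ms K_{\rm c}$ and $\Psi\in Q(H)$,
\begin{gather}
\add_t(f)\Psi=\add(f)\Psi+i\int_0^tJ_{b_f}(s)\Psi ds,\quad
a_t(f)\Psi=a(f)\Psi-i\int_0^tJ_{\overline{b_f}}(s)\Psi ds,\label{cook}\\
\|\hf^{1/2}e^{-itH}\Psi\|\le\|\hf^{1/2}\Psi\|+C|t|\|\Psi\|.\label{field}
\end{gather}
\end{lem}
\begin{proof}
The operator $\WW(f_t)=e^{-it\hf}\WW(f)e^{it\hf}$ preserves $Q(H)$ and commutes with $V$. Also $\WW(f_t)^*p_A\WW(f_t)=p_A-b(t)$, so that
\begin{equation}\label{shift}
\WW(f_t)^*\big(h+K(c(t))\big)\WW(f_t)=h+K(c(t)+b(t)).
\end{equation}
Differentiate $\WW_t$ weakly between vectors of $D(H)$. The terms containing $\hf$ cancel, and we get $\partial_t\WW_t=i\WW_t\alpha_t(K(b(t)))$. By \eqref{shift}, both sides of \eqref{covar} then solve the same equation. The first-order term in $f$, separated into its linear and antilinear parts, gives \eqref{cook}.

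Finally, apply \eqref{cook} to $\omega^{1/2}f_j$, where $\{f_j\}\subset\ms K_{\rm c}$ is an orthonormal basis of $\ms K$. We have $\sum_j|b_{\omega^{1/2}f_j}(x,t)|^2=\|\vp\|^2$. So Lemma \ref{root} (1) with $\ms Z=\ell^2$ gives \eqref{field}.
\end{proof}

Split $\ms K=\ms K_1\oplus\ms K_2$ according to $\vp\ne0$ and $\vp=0$. Then $\fff=\fff(\ms K_1)\otimes\fff(\ms K_2)$, and the photons in $\ms K_2$ evolve freely. Let $\hhh_1\subset\hhh$ be the subspace with no photons in $\ms K_2$. It reduces $H$ and $h$, and $\inf\sigma(H|_{\hhh_1})=E$. Its complement is absolutely continuous. Hence the singular subspace $\hhh_{\rm sing}=\hhh_{\rm ac}(H)^\perp$ lies in $\hhh_1$.

\begin{lem}\label{asym}
For $f\in\mathfrak f$ and $\Psi$ of bounded energy, the limits $a_\pm^\#(f)\Psi=\lim_{t\to\pm\infty}a_t^\#(f)\Psi$ exist. Moreover:
\begin{enumerate}
\item[\rm(1)] $\add_\pm(f)$ shifts the spectral support with respect to $H$ by the set $\omega(\supp f)$.
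\item[\rm(2)] $\sigma(H|_{\hhh_1})=\sigma(H)=[E,\infty)$.
\item[\rm(3)] $a_\pm(f)\psi=0$ for every $\psi\in\hhh_{\rm sing}$ of bounded energy.
\end{enumerate}
\end{lem}
\begin{proof}
The limits exist by \eqref{L1} and \eqref{cook}. They inherit the relations
\begin{gather*}
\|a_\pm^\#(f)\Psi\|\le C(\|f\|+\|\omega^{-1/2}f\|)\|\tH^{1/2}\Psi\|,\qquad
\|\add_\pm(f)\Psi\|\ge\|f\|\|\Psi\|,\\
e^{-itH}a^\#_\pm(f)e^{itH}=a^\#_\pm(f_t).
\end{gather*}
The last relation implies (1).

By Lemma \ref{filter}, $\mathfrak f$ has nonzero elements supported in any given subinterval of $\Gamma$. Apply the corresponding creation operators repeatedly to a vector in $\hhh_1$ with energy close to $E$. Since $\Gamma$ contains arbitrarily small numbers, (2) follows.

Plancherel's theorem in the variable $|k|$ gives $\int\|a(f_t)\Xi\|^2dt\le C_f\|\hf^{1/2}\Xi\|^2$. By Fatou's lemma,
$$\int\|a_\pm(f)e^{-itH}\psi\|^2dt\le C_f\|\tH^{1/2}\psi\|^2.$$
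For $\psi$ as in (3) and any $\Phi$, the function $(\Phi,a_\pm(f)e^{-itH}\psi)$ is the Fourier transform of a singular measure. Being square integrable, it vanishes.
\end{proof}

\section{Commutator estimates}
Fix $\lambda\in(E,\Sigma)+\Gamma$. Choose bounded nonempty open intervals $I$ and $I'$ with
$$\bar I\subset(E,\Sigma),\qquad \lambda\in I',\qquad \overline{I'-I}\subset\Gamma .$$
Let $\ms X$ be the space of vectors whose spectral support is a compact subset of $I$. Let
$$\ms Y=\{\psi\in\Ran1_{I'}(H)\mid a_+(f)\psi=a_-(f)\psi=0\text{ for all }f\in\mathfrak f\}.$$
Both spaces are invariant under $e^{itH}$. Let $\ms C$ be the space of bounded operators $O$ such that $(\psi,O\chi)=0$ for all $\psi\in\ms Y$ and $\chi\in\ms X$. It is weakly closed and invariant under $\alpha_t$.

Put $Y_q=\Sy(e^{iq\cdot x})$. A {\it word} with times $t_1,\dots,t_m$ is a product $\alpha_{t_1}(B_1)\cdots\alpha_{t_m}(B_m)$ in which each $B_j$ has the form $e^{iq\cdot x}$ or $Y_q$. This section proves the following proposition.

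\begin{prop}\label{key}
{\rm(1)} $Y_q\in\ms C$ if $|q|>\sup(I'-I)$.

{\rm(2)} Let $O_1\in\ms C$ be a linear combination of words whose times are all larger than $t_0$. Then $[\alpha_{t_0}(Y_q),O_1]\in\ms C$ for all $q\ne0$.
\end{prop}

We prove the two parts together, and refer to them as Case 1 and Case 2.

\subsection{Response to classical waves}
For $b,c\in\ms U$ put
\begin{equation}\label{Kbc}
K_{b,c}(t)=\alpha_t\Big(\Sy\big(2b(t)\cdot c(t)-J[b(t)]J[c(t)]-J[c(t)]J[b(t)]\big)\Big).
\end{equation}
By \eqref{ric}, this is the mixed second derivative of $\alpha_t(K)$ at $0$. It satisfies $\|K_{b,c}(t)\|\le C\jp t^{-2}\|b\|_*\|c\|_*$.

\medskip\noindent{\it Case 1.} We define
\begin{align}
R_1^L(c)&=\int_{-L}^LJ_c(t)dt,\notag\\
R_2^L(b,c)&=\int_{-L}^LK_{b,c}(t)dt+i\iint_{-L<s<t<L}[J_b(s),J_c(t)]\,ds\,dt.\label{R2a}
\end{align}

\noindent{\it Case 2.} After a time translation we may assume that $t_0<-\ell$ and that the times of $O_1$ lie in $(-\ell,\ell)$, for some $\ell>0$. We replace $O_1$ by
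\begin{equation}\label{smear}
O=\int\theta_0(\sigma)\alpha_\sigma(O_1)d\sigma,\qquad\theta_0\in C_{\rm c}^\infty(\RR),
\end{equation}
where $\supp\theta_0$ is so close to $0$ that all times stay in $(-\ell,\ell)$. Then $O\in\ms C$, and $O$ and $O^*$ preserve $D(\tH^3)$. It suffices to prove (2) for $O$, because $O_1$ is a strong limit of such operators.

For a small pair $u=(b,G)$ and $L\ge\ell$, let $O^L[u]$ be obtained from $O$ by replacing each factor $\alpha_t(B)$ by
$$U_u(t,-L)^{-1}\alpha_t(B[u(t)])U_u(t,-L).$$
Here $B[u]=B$ if $B=e^{iq\cdot x}$, while $Y_q[u]$ is defined like $Y_q$ with $h+K(u)$ in place of $h$. Let $D_b$ and $D_G$ denote the complex linear directional derivatives at $u=0$. We define
$$R_1^L(c)=D_cO^L,\qquad R_2^L(b,c)=D_bD_cO^L.$$
Since $O^L[u]=U_u(-\ell,-L)^{-1}O^\ell[u]U_u(-\ell,-L)$, we have
\begin{align}
R_1^L(c)={}&D_cO^\ell+i\int_{-L}^{-\ell}[J_c(t),O]dt,\notag\\
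R_2^L(b,c)={}&D_bD_cO^\ell+i\int_{-L}^{-\ell}\Big([J_b(t),D_cO^\ell]+[J_c(t),D_bO^\ell]+[K_{b,c}(t),O]\Big)dt\notag\\
&-\iint_{-L<s<t<-\ell}\Big([J_b(s),[J_c(t),O]]+[J_c(s),[J_b(t),O]]\Big)ds\,dt.\label{R2b}
\end{align}

The derivatives of $O^\ell$ are computed from the Dyson series, from \eqref{ric}, and from $Y_q[u]=\Sy(e^{iq\cdot x}-KY_q[u]-Y_q[u]K)$. Each is a finite sum of integrals of products of local operators. The integrals converge absolutely, also after conjugation by a weight. They have the following structure, in which all times lie in $[-\ell,\ell]$.
\begin{itemize}
\item In $D_bO^\ell$, each product contains $b$ in exactly one factor $J[b(s)]$.
\item In $D_GO^\ell$, each product contains $G$ in exactly one factor $G(s)$.
\item $D_bD_cO^\ell$ equals $D_GO^\ell$ with $G=2b\cdot c$, plus terms containing exactly one factor $J[b(s)]$ and one factor $J[c(t)]$.
\end{itemize}

\begin{lem}\label{comm}
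Let $f\in\mathfrak f$ and $c\in\ms U$. As forms on $Q(H)$,
$$R_2^L(b_f,c)=[R_1^L(c),\add_{-L}(f)].$$
In Case 2 we also have $R_1^L(b_f)=[O,\add_{-L}(f)]$.
\end{lem}
\begin{proof}
Let $f$ be small, $b=b_f+\overline{b_f}$, and $c$ small and real. In Case 2, \eqref{covar} and \eqref{shift} give $\WW_{-L}^*O^L[c]\WW_{-L}=O^L[c+b]$. In Case 1 they give
$$\WW_{-L}^*J_c(t)\WW_{-L}=U_b(t,-L)^{-1}\alpha_t\Big(\tfrac{d}{d\ve}K(b(t)+\ve c(t))\big|_{\ve=0}\Big)U_b(t,-L).$$
Differentiate at $f=0$, and in Case 2 also at $c=0$. Then take the part that is linear in $f$. The identities extend to all $c$ by linearity.
\end{proof}

Let $\psi\in\ms Y$ and $\chi\in\ms X$. By \eqref{L1}, the vectors $R_1^L(c)\chi$ and $R_1^L(c)^*\psi$ converge in norm as $L\to\infty$. In \eqref{R2a} and \eqref{R2b}, every term with two factors $J(s),J(t)$ can be estimated by letting one factor act to the left, on $\psi$ or $O^*\psi$, and the other to the right, on $\chi$ or $O\chi$. For example,
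\begin{equation}\label{two}
|(\psi,J_b(s)J_c(t)O\chi)|\le C\|b\|_*\|c\|_*N_\psi(s)N_{O\chi}(t).
\end{equation}
Hence the limits
$$\rho_1(c)=\lim_{L\to\infty}(\psi,R_1^L(c)\chi),\qquad \rho_2(b,c)=\lim_{L\to\infty}(\psi,R_2^L(b,c)\chi)$$
exist. They are bounded linear and bilinear forms on $\ms U$, and
\begin{equation}\label{tail}
|\rho_2(b,c)-(\psi,R_2^L(b,c)\chi)|\le C\|b\|_*\|c\|_*L^{-1/2}.
\end{equation}
The analogous bound holds for $\rho_1$.

\subsection{Causality}
\begin{lem}\label{causal}
Let $b,c\in\ms U_0$. There is $\delta>0$ such that $\rho_2(b^T,c)=O(e^{-\delta T})$ as $T\to+\infty$. In Case 2 the same is true of $\rho_1(b^T)$.
\end{lem}
\begin{proof}
By Lemma \ref{decay} we can fix a small $\eta$ with $\sup_t\|e^{-itH}\chi\|_{2\eta}<\infty$. The function $w=\int_{S^2}e^{\eta n\cdot x}dn$ is a weight. It satisfies $w^{-1}\le C\jp xe^{-\eta|x|}$ and $\|w\Psi\|\le C\|\Psi\|_\eta$. The field $b^T(s)$ is $O(\jp{s-T}^{-1})$, and it is supported where $|x|=|s-T|+O(1)$. So Lemma \ref{weight} yields
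\begin{equation}\label{a}
\|J[b^T(s)]\Psi\|+\||b^T(s)|\Psi\|\le Ce^{-\eta|s-T|}\|\Psi\|_\eta .
\end{equation}
This also holds with $2\eta$ in place of $\eta$. Using $\|\Xi\|_\eta^2\le\|\Xi\|\,\|\Xi\|_{2\eta}$ and the locality of $J$, we obtain
\begin{equation}\label{b}
\|J[b^T(s)]e^{-isH}\chi\|_\eta\le Ce^{-\eta|s-T|}.
\end{equation}
Both estimates apply to $c$ with $T=0$. We claim that all integrands in $R_2^L(b^T,c)\chi$ are $O(e^{-\eta T/2})$, uniformly in the time variables.

{\it Case 1.} Let $s<t$. By \eqref{a}, \eqref{b} and Lemma \ref{cone}, both $J_{b^T}(s)J_c(t)\chi$ and $J_c(t)J_{b^T}(s)\chi$ have norm at most
$$Ce^{-\eta|s-T|}e^{\eta(t-s)}e^{-\eta|t|}\le Ce^{-\eta T}.$$
In $K_{b^T,c}(t)\chi$ we may apply \eqref{a} to either field. This gives the bound $C\min\{e^{-\eta|t|},e^{-\eta|t-T|}\}\le Ce^{-\eta T/2}$.

{\it Case 2.} Expand \eqref{R2b} into products. Each product contains $b^T$ in exactly one factor, at a time $s\le\ell$. Let $\Xi$ be the vector on which this factor acts when the product is applied to $\chi$. We show that $\|\Xi\|_\eta\le Ce^{\eta|s|}$.

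By \eqref{b} and Lemma \ref{cone}, $\|J_c(t)\chi\|_\eta\le C$ for all $t$. The operator $O$ and the factors in the derivatives of $O^\ell$ are local. So the bound on $\Xi$ follows from Lemma \ref{cone}, unless a factor $J_c(t)$ with $t<-\ell$ stands to the right of $b^T$ and is not next to $\chi$. The only such product is $J_{b^T}(s)J_c(t)O$ with $s<t<0$. For it,
$$\|\Xi\|_\eta=\|e^{i(t-s)H}J[c(t)]e^{-itH}O\chi\|_\eta\le Ce^{\eta(t-s)}e^{\eta|t|}=Ce^{\eta|s|}.$$
By \eqref{a}, each integrand is therefore at most $Ce^{-\eta(T-s)+\eta|s|}\le Ce^{-\eta T}$. This proves the claim.

Together with \eqref{tail} we get
$$|\rho_2(b^T,c)|\le CL^2e^{-\eta T/2}+C\jp T^2L^{-1/2}.$$
Take $L=e^{\eta T/8}$. The proof for $\rho_1$ is the same, with the factors containing $c$ omitted.
\end{proof}

\begin{lem}\label{vanish}
$\rho_2(b,c)=0$ for all $b,c\in\ms U_0$.
\end{lem}
\begin{proof}
We first make a general observation. Let $\rho$ be a bounded linear functional on $\ms U$ such that $\rho(b^T)$ decays exponentially as $T\to+\infty$, for each $b\in\ms U_0$. Suppose that $\rho(b_f)=0$ for all $f\in\mathfrak f$ with frequencies in some open subinterval of $\Gamma$. By Lemma \ref{filter}, the Fourier transform of $T\mapsto\rho(b^T)$ vanishes on that interval. So $\rho=0$ on $\ms U_0$ by Lemma \ref{gap}.

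Given $\chi\in\ms X$, choose an interval of frequencies in $\Gamma$ so low that $\chi'=\add_-(f)\chi\in\ms X$ for all $f\in\mathfrak f$ with frequencies in it. This is possible by Lemma \ref{asym} (1). Call such $f$ soft.

Next we show that $\rho_1=0$ on $\ms U_0$, for all $\psi\in\ms Y$ and $\chi\in\ms X$. In Case 2, Lemma \ref{comm} gives, for soft $f$,
$$\rho_1(b_f)=(\psi,O\chi')-(a_-(f)\psi,O\chi)=0.$$
So the observation applies, by Lemma \ref{causal}.

In Case 1, \eqref{cook} gives
$$i\rho_1(b_f)=(a_+(f)\psi-a_-(f)\psi,\chi)=0\qquad\text{for all }f\in\mathfrak f.$$
Replacing $c$ by $c^T$ amounts to replacing $\psi,\chi$ by $e^{-iTH}\psi,e^{-iTH}\chi$. By \eqref{L1}, $\rho_1(c)$ is a bounded form in $\psi$ and $\chi$ on subspaces of bounded energy. So $\rho_1(c^T)$ contains only frequencies $e^{i\nu T}$ with $\nu\in\overline{I'-I}$. Choose $\hat\theta\in C_{\rm c}^\infty(\Gamma)$ equal to $1$ near this set. Then $\rho_1(c)=\int\theta(T)\rho_1(c^T)dT=0$ by Lemma \ref{filter}.

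Finally let $c\in\ms U_0$ and let $f$ be soft. By Lemma \ref{comm},
$$\rho_2(b_f,c)=\lim_{L\to\infty}\Big\{(R_1^L(c)^*\psi,\add_{-L}(f)\chi)-(a_{-L}(f)\psi,R_1^L(c)\chi)\Big\}.$$
The second term tends to $0$. The first tends to $\rho_1(c)$ formed with $\chi'$ in place of $\chi$, which is $0$. Now apply the observation to $\rho_2(\cdot,c)$.
\end{proof}

\subsection{High-frequency waves}
Let $G(x,t)$ be a function with $\|G(t)\|_\infty\le C\jp t^{-2}$. The response to the change $M^2\to M^2+G$ is
$$\rho_0(G)=\begin{cases}
\displaystyle\int_\RR\big(\psi,\alpha_t(\Sy(G(t)))\chi\big)dt&\text{in Case 1},\\[3mm]
\displaystyle(\psi,D_GO^\ell\chi)+i\int_{-\infty}^{-\ell}\big(\psi,[\alpha_t(\Sy(G(t))),O]\chi\big)dt&\text{in Case 2}.
\end{cases}$$
It is an absolutely convergent integral of matrix elements of the multiplication operators $G(t)$. Hence
$$\rho_0(G)=\iint G(x,t)\kappa(x,t)\,dx\,dt,\qquad\sup_t\|\kappa(\cdot,t)\|_{L^1}<\infty .$$
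In Case 2 the terms coming from $Y_q[u]$ have this form because of the smearing \eqref{smear}, and $\kappa=0$ for $t>\ell$. By \eqref{Kbc} and the structure of the derivatives of $O^\ell$,
\begin{equation}\label{split}
\rho_2(b,b)=2\rho_0(b\cdot b)+\beta(b),
\end{equation}
where $\beta(b)$ collects the terms with two factors $J$.

\begin{lem}\label{ray}
Let $m\in C(S^2)$, let $g$ be a Schwartz function on $\RR^3$, and put $G(x,t)=\int_{S^2}m(n)g(x-tn)dn$. Then $\rho_0(G)=0$.
\end{lem}
\begin{proof}
Let $g_1\in C_{\rm c}^\infty(\RR^3)$ be real and radial, and let $e_1,e_2,e_3$ be the standard basis. For $\nu\ge1$ let $b_\nu\in\ms U_0$ be the real wave with data
$$b_\nu(0)=\nu^{-1}\operatorname{curl}\big(g_1(x)\sin(\nu x_3)e_2\big),\qquad\partial_tb_\nu(0)=-\partial_3b_\nu(0).$$
Its spatial Fourier transform evolves by the multiplier $\cos|k|t-i(k_3/|k|)\sin|k|t$, which has modulus at most $1$. Hence $b_\nu(t)$ is bounded in $L^2\cap L^\infty$, uniformly in $\nu$ and $t$. The transform is concentrated near $\pm\nu e_3$, where the multiplier is $e^{-ik_3t}+o(1)$. So for fixed $t$, uniformly in $x$,
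$$b_\nu(x,t)=-g_1(x-te_3)\cos(\nu(x_3-t))\,e_1+o(1).$$
In particular $b_\nu(t)\to0$ and $b_\nu(t)\cdot b_\nu(t)\to\frac12g_1(x-te_3)^2$ weak-$*$.

We now average over Euclidean motions. Let $g_2\in C_{\rm c}^\infty(\RR^3)$ be supported in $B_d=\{|y|\le d\}$. For $\gamma=(R,y)\in Z=SO(3)\times B_d$ put
$$b_{\nu,\gamma}(x,t)=Rb_\nu(R^{-1}(x-y),t).$$
The Haar measure of $\{R\mid|x-Rz|\le d\}$ is at most $C\jp z^{-2}$. Also $b_\nu(z,t)=0$ unless $|z|=|t|+O(1)$, uniformly in $\nu$. Therefore
\begin{equation}\label{avg}
\int_Z|b_{\nu,\gamma}(x,t)|^2d\gamma\le C\jp t^{-2}\|b_\nu(t)\|_{L^2}^2\le C\jp t^{-2},
\end{equation}
and the left side vanishes unless $|x|=|t|+O(1)$. Thus $(b_{\nu,\gamma})_\gamma$, regarded as a field with values in $\CC^3\otimes L^2(Z)$, has $\|\cdot\|_*$-norm bounded uniformly in $\nu$.

Insert $b_{\nu,\gamma}$ into \eqref{split}. The left side is zero by Lemma \ref{vanish}. Integrate against $m(Re_3)g_2(y)d\gamma$ and let $\nu\to\infty$.

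For fixed $\gamma$ and fixed times, each integrand of $\beta(b_{\nu,\gamma})$ is bounded and tends to $0$ by Lemma \ref{root} (3). After integration over $\gamma$, we estimate as in \eqref{two}, using the Schwarz inequality on $Z$ and the $L^2(Z)$-valued form of \eqref{L1}. The terms with two times outside the derivatives of $O^\ell$ are then bounded by products $CN_\Psi(s)N_{\Psi'}(t)$. Those with one such time are bounded by $CN_\Psi(t)$ or $C\jp t^{-2}$. Here $\Psi,\Psi'$ are among $\psi,O^*\psi,\chi,O\chi$. These majorants are integrable and independent of $\nu$. Hence the contribution of $\beta$ tends to $0$.

By \eqref{avg} and dominated convergence, the contribution of $\rho_0$ tends to a nonzero multiple of $\rho_0(G)$ with $g=g_2*g_1^2$. So the lemma holds for such $g$. Finally, for general $g$ we have
$$\|G(t)\|_\infty\le C\jp t^{-2}\|\jp x^3g\|_\infty.$$
The functions $g_2*g_1^2$ span a subspace that approximates every Schwartz function in this norm. This completes the proof.
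\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Put $r(q,t)=\int e^{iq\cdot x}\kappa(x,t)dx$. This function is bounded, and continuous in $q$. Fix $q_1\ne0$ and $\mu\in C_{\rm c}^\infty(-1,1)$. Let
$$m(n)=\mu(n\cdot q_1/|q_1|),\qquad\tilde m(\xi)=\int_{S^2}m(n)e^{-in\cdot\xi}dn.$$
For $q$ near $q_1$ the phase $n\cdot q$ has no critical point on $\supp m$. So $\tilde m(tq)$ decays rapidly in $t$, uniformly in such $q$. Apply Lemma \ref{ray} to $g(x)=\int\hat g(q)e^{iq\cdot x}dq$, and let $\hat g$ concentrate at $q_1$. We obtain
$$0=\int r(q_1,t)\tilde m(tq_1)dt=2\pi\int r(q_1,t)\int\mu(\sigma)e^{-it|q_1|\sigma}d\sigma\,dt.$$
Thus for every $q\neq0$ the Fourier transform of $r(q,\cdot)$ vanishes on $(-|q|,|q|)$.

In Case 1, $r(q,t)=(\psi,\alpha_t(Y_q)\chi)$ has all its frequencies in $\overline{I'-I}$. So it vanishes when $|q|>\sup(I'-I)$.

In Case 2, $r(q,t)=0$ for $t>\ell$. By Lemma \ref{gap}, $r(q,\cdot)=0$ almost everywhere. For $t<-\ell$ this function equals $i(\psi,[\alpha_t(Y_q),O]\chi)$, which is continuous. So it vanishes at $t_0$.
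\end{proof}

\section{Absolute continuity}
To turn the commutators of Proposition \ref{key} into products, we let $q$ be large. Put
$$h(q)=e^{-iq\cdot x}he^{iq\cdot x},\qquad H(q)=e^{-iq\cdot x}He^{iq\cdot x}=H+h(q)-h.$$
Iterating \eqref{gauge} gives $\|h(q)-h\|\le C|q|$.

\begin{lem}\label{high}
Let $|q|\to\infty$ and $n=q/|q|$.
\begin{enumerate}
\item[\rm(1)] $(h(q)-|q|-n\cdot p_A)\Psi\to0$ for $\Psi\in D(h^2)$. Both $h(q)/|q|$ and $H(q)/|q|$ tend to $1$ in the strong resolvent sense.
\item[\rm(2)] For $\Psi\in D(h^{1/2})$ we have $|q|\|Y_q\Psi\|\le C\|h^{1/2}\Psi\|$ and $(|q|Y_q-e^{iq\cdot x})\Psi\to0$.
\item[\rm(3)] $Y_{q_0}e^{-isH}e^{iq\cdot x}\to0$ strongly, for fixed $q_0$ and $s$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) For $\Psi\in D(h^2)$,
$$(h(q)-|q|)\Psi=(h(q)+|q|)^{-1}(h^2+2q\cdot p_A)\Psi.$$
This stays bounded, so $h(q)/|q|\to1$ in the strong resolvent sense. Then $2|q|(h(q)+|q|)^{-1}\to1$ strongly, which gives the first claim. It also follows that $(h(q)-h)/|q|\to1$ strongly. Hence $H(q)/|q|\to1$ on $D(H)$.

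(2) Let $B_q$ be the closure of $h(q)^{-1}n\cdot(p_A+q)$. It is a contraction, and $B_q\to1$ strongly by (1). Insert $|q|=h(q)B_q-n\cdot p_A$ into $e^{-iq\cdot x}Y_q=\int e^{-\tau h(q)}e^{-\tau h}d\tau$ and integrate by parts:
$$|q|e^{-iq\cdot x}Y_q\Psi=B_q\Psi-\int_0^\infty e^{-\tau h(q)}(B_qh+n\cdot p_A)e^{-\tau h}\Psi\,d\tau.$$
The integrand is bounded by $C\tau^{-1/2}e^{-M\tau}\|h^{1/2}\Psi\|$. It tends to $0$ for each $\tau>0$.

(3) Let $\Psi\in\hhh_{\rm fin}$ and $\Xi_q=e^{-isH}e^{iq\cdot x}\Psi$. Since $Y_{q_0}h^{1/2}$ is bounded, it suffices to show $h^{-1}\Xi_q\to0$. Put $B=j(x/R)(1+\hf/R)^{-1}$, where $j\in C_{\rm c}^\infty$ equals $1$ near $0$. By Lemma \ref{cone} and \eqref{field}, $\sup_q\|(1-B)\Xi_q\|\to0$ as $R\to\infty$.

Fix $R$. Since $A(1+\hf)^{-1}$ is bounded, $B^*$ maps $D(h)$ into $D(|p|)\cap D(\hf)$. The images have compact support in $x$, so they lie in $Q(H)$. Hence $h^{-1}B\tH^{1/2}$ is bounded. Finally, $\|\tH^{-1/2}\Xi_q\|=\|(H(q)-E+1)^{-1/2}\Psi\|\to0$ by (1). Thus $h^{-1}B\Xi_q\to0$.
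\end{proof}

By Lemmas \ref{asym} (2) and \ref{high} (2), we can fix $q_0$ with $|q_0|>\sup(I'-I)$ such that $Y_{q_0}\chi_0\ne0$ for some $\chi_0\in\ms X\cap\hhh_1$. Let $\ms M$ be the closed span of the vectors
\begin{equation}\label{M}
e^{ik_1\cdot x}e^{is_1H}\cdots e^{ik_m\cdot x}e^{is_mH}Y_{q_0}\chi,\qquad m\ge0,\ k_j\in\RR^3,\ s_j\in\RR,\ \chi\in\ms X.
\end{equation}

\begin{lem}\label{orth}
$\ms Y\perp\ms M$.
\end{lem}
\begin{proof}
We show by induction on $m$ that
\begin{equation}\label{ind}
\alpha_{t_1}(e^{ik_1\cdot x})\cdots\alpha_{t_m}(e^{ik_m\cdot x})\alpha_{t_{m+1}}(Y_{q_0})\in\ms C\qquad\text{if }t_1<\dots<t_{m+1}.
\end{equation}
The case $m=0$ is Proposition \ref{key} (1). Let $O_1\in\ms C$ be a word of this form with $t_1>0$. By time invariance it suffices to show $e^{ik\cdot x}O_1\in\ms C$. We may replace $O_1$ by a smeared operator $O$ as in \eqref{smear}, with all times still positive.

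Fix $\vartheta>0$, and put $q'=k-q$ and $t'=-\vartheta/|q|$. Apply Proposition \ref{key} (2) twice to each $\alpha_\sigma(O_1)$ and integrate over $\sigma$. For large $|q|$ this gives
\begin{equation}\label{double}
|q|^2\big(\psi,[\alpha_{t'}(Y_{q'}),[Y_q,O]]\chi\big)=0,\qquad\psi\in\ms Y,\ \chi\in\ms X.
\end{equation}
By Lemma \ref{high} (1) and (2), every $\Psi\in Q(H)$ satisfies, in norm,
$$|q|Y_{\pm q}\Psi=e^{\pm iq\cdot x}\Psi+o(1),\qquad
|q|\alpha_{t'}(Y_{\pm q'})\Psi=e^{-i\vartheta}e^{\pm iq'\cdot x}\Psi+o(1).$$
Note that $Y_q^*=Y_{-q}$, and that $\psi,\chi,O^*\psi,O\chi$ belong to $Q(H)$.

Expand \eqref{double} into four terms. The two terms with $O$ in the middle tend to $0$, because $Oe^{iq\cdot x}\chi\to0$ and $Oe^{iq'\cdot x}\chi\to0$ by Lemma \ref{high} (3). The other two give, in the limit $|q|\to\infty$,
$$e^{i\vartheta}(\psi,e^{ik\cdot x}O\chi)+e^{-i\vartheta}(\psi,Oe^{ik\cdot x}\chi)=0.$$
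Since $\vartheta$ is arbitrary, both matrix elements vanish. This proves \eqref{ind}.

Thus $\ms Y$ is orthogonal to the vectors \eqref{M} with all $s_j>0$. As a function of one variable $s_j$, the scalar product is bounded and has its frequencies in $[E,\infty)$. Lemma \ref{gap} removes the restrictions $s_j>0$ one at a time.
\end{proof}

\begin{lem}\label{irr}
$\hhh_1\subset\ms M$.
\end{lem}
\begin{proof}
The orthogonal projection $P$ onto $\ms M$ commutes with $H$ and with all functions of $x$. So it commutes with the bounded operator $H(q)-H-|q|=h(q)-h-|q|$. Let $q\to\infty$ in the directions $n$ and $-n$. By Lemma \ref{high} (1),
$$(P\Phi,(\pm n\cdot p_A-h)\Psi)=((\pm n\cdot p_A-h)\Phi,P\Psi),\qquad\Phi,\Psi\in D(h^2).$$
Hence $P$ commutes with $h$, and $Pp_A=p_AP$ on $D(h)$. Subtracting the forms of $h$ and $V$ from that of $H$ on $\hhh_{\rm fin}$, we see that $P$ also commutes with $\hf$.

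The domain $D(h)\cap D(\hf)=D(|p|)\cap D(\hf)$ is therefore invariant under $P$ and $e^{it\hf}$. On this domain $P$ commutes with $p-A(x,t)$, where $A(x,t)=e^{it\hf}A(x)e^{-it\hf}$. By the Riemann-Lebesgue lemma, $A(x,t)\to0$ weakly on $D(\hf)$ as $t\to\infty$. So $P$ commutes separately with $p$ and with $A(x,t)$. The domain is a core for the components of these operators.

It follows that $P=1\otimes P_1$, where $P_1$ commutes with $\WW(f)$ for all $f$ in the closed real span of the functions $ie^{it\omega}\phi_{x,\mu}$. This span is $\ms K_1$. Indeed, if ${\rm Re}(g,ie^{it\omega}\phi_{x,\mu})=0$ for all $t$, then $(g,\phi_{x,\mu})=0$, because $\omega>0$. If this holds for all $x$ and $\mu$, then $g\vp=0$.

By the irreducibility of the Fock representation, $P$ acts only on the factor $\fff(\ms K_2)$. Its range contains the nonzero vector $Y_{q_0}\chi_0\in\hhh_1$. So $P$ fixes the vacuum of that factor, and the lemma follows.
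\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Lemma \ref{asym} (2) gives $\sigma(H)=[E,\infty)$. Let $\lambda\in(E,\Sigma)+\Gamma$, and choose $I$ and $I'$ as in Section 5. A vector $\psi\in\hhh_{\rm sing}\cap\Ran1_{I'}(H)$ lies in $\hhh_1$, and it lies in $\ms Y$ by Lemma \ref{asym} (3). Lemmas \ref{orth} and \ref{irr} then give $\psi=0$. So $H$ is purely absolutely continuous near $\lambda$.

The set $(E,\Sigma)+\Gamma$ equals $(E,\infty)$ under the hypotheses of (1). It contains $(E,\Sigma+\Lambda)$ under the hypothesis of (2).
\end{proof}

\section{Appendix}
\subsection{A uniqueness lemma}
The following fact is classical.
\begin{lem}\label{gap}
Let $F$ be a measurable, polynomially bounded function on $\RR$ with $F(T)=O(e^{-\delta T})$ as $T\to+\infty$, for some $\delta>0$. If the Fourier transform of $F$ vanishes on a nonempty open interval, then $F=0$ almost everywhere.
\end{lem}
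\begin{proof}
The function $\int F(T)e^{izT}dT$ is analytic in the strip $-\delta<{\rm Im}\,z<0$. Its distributional boundary value on the real axis is the Fourier transform of $F$. By the one-dimensional edge-of-the-wedge theorem it continues analytically, as zero, across the interval. So it vanishes identically.
\end{proof}

\subsection{Binding}
We adapt an argument of Hiroshima and Sasaki \cite{HS}, given there for the model with spin.
\begin{lem}\label{binding}
Condition \eqref{bind} implies $E<\Sigma$.
\end{lem}
\begin{proof}
Let $H_0$ be the Hamiltonian with $V=0$, and let $E_0=\inf\sigma(H_0)$. Clearly $\Sigma\ge E_0+\liminf_{|x|\to\infty}V(x)$. Let $\Psi\in Q(H_0)$ be normalized, and put $\Psi_y=f(x-y)\Psi$. By translation invariance $H_0+V(\cdot-y)\ge E$. Therefore
\begin{align*}
E&\le\int(\Psi_y,(H_0+V(\cdot-y))\Psi_y)dy\\
&=(\Psi,\hf\Psi)+(f,Vf)+\int|\hat f(q)|^2(\Psi,h(q)\Psi)dq .
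\end{align*}
The function $|\hat f|^2$ is even. Operator concavity of the square root gives
$$\tfrac12(h(q)+h(-q))\le\sqrt{h^2+q^2}\le h+\sqrt{q^2+M^2}-M.$$
Taking the infimum over $\Psi$, we find $E\le E_0+(f,(\sqrt{p^2+M^2}-M+V)f)<\Sigma$.
\end{proof}

\end{document}
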